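\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\En}{\mathcal E_n}
\newcommand{\h}{\mathfrak h}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\argmin}{argmin}
\DeclareMathOperator{\dv}{div}

\title[Non-uniqueness for supercritical fractional Burgers]{Non-uniqueness for supercritical fractional stochastic Burgers via particle systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

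\begin{document}

\begin{abstract}
We show that stationary energy solutions of the fractional stochastic Burgers equation on the torus, with dissipation of order $\gamma$, are not unique in law for any $\gamma\in(1,3/2)$ and any non-zero coupling. Uniqueness is known for $\gamma\ge3/2$, so the threshold given by scaling is sharp. We obtain solutions as limits of a totally asymmetric exclusion process perturbed by rare long jumps, by means of a second-order Boltzmann--Gibbs principle. An explicit corrector shows that these limits carry randomness which is not generated by the initial condition and the driving noise. We use this randomness to construct a continuum of other solutions.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The macroscopic level}
The fractional stochastic Burgers equation on $\T=\R/\mathbb Z$ reads
\begin{equation}\label{sbe}
du_t=\Lambda u_t\,dt-\lambda\,\partial_x(u_t^2)\,dt+\sqrt{-2\Lambda}\,d\mathcal W_t,\qquad \Lambda=-(-\Delta)^{\gamma/2},
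\end{equation}
where $\mathcal W$ is a cylindrical Wiener process. For $\gamma=2$ it is the derivative of the KPZ equation. It formally preserves the white noise, whose square is not defined. Under the scaling that preserves the linear part, the coupling at length $\ell$ is $\lambda\ell^{\gamma-3/2}$. The equation is therefore subcritical for $\gamma>3/2$, critical for $\gamma=3/2$ and supercritical for $\gamma<3/2$.

Energy solutions give a meaning to the time integral of the non-linear term. They were introduced by Gon\c calves and Jara \cite{GJ14} and refined by Gubinelli and Jara \cite{GuJ}, who added a condition on the reversed process and proved existence for \eqref{sbe} for every $\gamma>1$. Gubinelli and Perkowski proved uniqueness in law for $\gamma=2$ in \cite{GP18} and in the whole subcritical regime in \cite{GP20}. The critical case was settled by Gr\"afner and Perkowski \cite{GrP23}; see also \cite{GPP}.

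This leaves the range $1<\gamma<3/2$, where solutions exist. Weak uniqueness of supercritical energy solutions is recorded as open in \cite{GrP24}, where it is proved for certain supercritical equations in finite dimension. Already in \cite[Section 1]{GuJ} it was left undecided whether solutions can fail to be adapted to their initial condition and noise. Convex integration gives non-uniqueness for other supercritical singular SPDEs \cite{HZZ}, but for a different notion of solution, which does not prescribe an invariant measure or the reversed dynamics.

In this article we answer both questions for \eqref{sbe}. For every $\gamma\in(1,3/2)$ and $\lambda\ne0$ there are energy solutions which are not adapted to their initial condition and noise, and uniqueness in law fails on every time interval.

\subsection{The microscopic level}
Fractional Burgers equations were derived from exclusion processes with long jumps by Gon\c calves and Jara \cite{GJ18} on the line, and by Cardoso and Gon\c calves \cite{CG} on an interval with reservoirs. In those models the long jumps also carry the asymmetry. Since the rates must be non-negative, the non-linear term then survives only if $\gamma\ge3/2$.

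We let the asymmetry come from nearest-neighbour jumps instead. Our model is the totally asymmetric simple exclusion process (TASEP) on a ring of $n$ sites, with additional symmetric exchanges at distance $z$ at rate of order $n^{\gamma-3/2}|z|^{-1-\gamma}$. We observe it at times of order $n^{3/2}$.

\subsection{Strategy of the proof and final comments}
The first ingredient is the multi-scale proof of the second-order Boltzmann--Gibbs principle, in the long-jump form of \cite{GJ18,CG}. It uses only the symmetric long jumps and only the inequality $\gamma>1$, and it shows that the limit points of the density field solve \eqref{sbe}. The martingale that the TASEP jumps contribute to a smooth observable vanishes in the limit.

The second ingredient is a non-smooth observable $G$ for which this martingale does not vanish. It is the expected minimum of the height function plus an independent copy. The TASEP generator maps $G$ exactly to the quadratic term controlled by the Boltzmann--Gibbs principle. Its long-jump energy is governed by a planar random walk in a wedge of angle $2\pi/3$, and stays bounded when $\gamma<3/2$. Together, these facts produce a martingale of the limit which is orthogonal to the driving noise. The function $G$ is a zero-temperature lattice analogue of the explicit corrector for the periodic KPZ equation found by Gu and Komorowski \cite{GK}. The same wedge appears in the work of Dunlap, Gu and Komorowski \cite{DGK} on the diffusion constant of that equation.

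Finally we change the measure. The link between orthogonal martingales and non-uniqueness goes back to Jacod and Yor \cite{JY}. Their change of measure need not preserve the white noise marginals or the backward martingale problem. We preserve both by multiplying a backward martingale on one time interval by a forward martingale on a later one.

We work only on the torus. We do not prove that the whole sequence of density fields converges, and we do not address uniqueness within the smaller class of Markov solutions.

\medskip
\noindent\textbf{Outline of the article.}
Section \ref{sec:stat} contains the definitions and the three main theorems. In Section \ref{sec:tight} we prove tightness and characterize the limit points, using estimates on the non-linear term that are established in Section \ref{sec:BG}. The orthogonal martingale is constructed in Section \ref{sec:anom}, and non-uniqueness is deduced in Section \ref{sec:nonuniq}. Appendix \ref{app} gathers the estimates that do not involve the dynamics.

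\section{Statement of results}\label{sec:stat}

Throughout, $\gamma\in(1,3/2)$ and $\lambda>0$ are fixed. The case $\lambda<0$ follows by replacing $u$ with $-u$. Implicit constants in $\lesssim$ never depend on $n$.

\subsection{The stochastic partial differential equation}
For $w\in\T$ let $|w|$ be its distance to $0$. The operator $\Lambda$ has an even kernel $J$, the periodization of a multiple of $|\cdot|^{-1-\gamma}$, so that $J(w)\asymp|w|^{-1-\gamma}$ and
\begin{gather*}
\Lambda\varphi(v)=\frac12\int_\T J(w)\big[\varphi(v+w)+\varphi(v-w)-2\varphi(v)\big]dw,\\
\|\varphi\|_\gamma^2:=-\int_\T\varphi\Lambda\varphi=\int_\T\int_0^{1/2}J(w)\big[\varphi(v+w)-\varphi(v)\big]^2dw\,dv.
\end{gather*}
Let $\mathcal D'$ be the dual of $C^\infty(\T)$, and let $(e_j)_{j\ge1}$ be the real trigonometric orthonormal basis of the mean-zero functions in $L^2(\T)$. We denote by $\mu$ the law of the mean-zero white noise: under $\mu$, $u(1)=0$ and the $u(e_j)$ are independent standard Gaussians.

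Fix a smooth even probability density $\rho$ supported in $[-1/2,1/2]$. For $\varepsilon\in(0,1/8)$ set $\rho_\varepsilon=\varepsilon^{-1}\rho(\cdot/\varepsilon)$, $\omega_\varepsilon=\rho_\varepsilon*\rho_\varepsilon$ and
\[
\A^\varepsilon_{s,t}(\varphi)=\int_s^t\int_\T (u_r*\rho_\varepsilon)(v)^2\varphi'(v)\,dv\,dr.
\]

\begin{definition}\label{def:energy}
A probability measure on $C([0,T],\mathcal D')$ is a \emph{stationary energy solution} of \eqref{sbe} if the following hold for every $\varphi\in C^\infty(\T)$.
\begin{enumerate}
\item For every $t$, $u_t$ has law $\mu$.
\item There is $C$ such that $\E[(\A^\varepsilon_{s,t}(\varphi)-\A^\delta_{s,t}(\varphi))^2]\le C(t-s)\varepsilon^{\gamma-1}$ for $\delta<\varepsilon$ and $s\le t$. We denote the $L^2$ limit as $\varepsilon\to0$ by $\A_{s,t}(\varphi)$.
\item In the filtration $\F_t=\sigma(u_s:s\le t)$, the process
\[
M_t(\varphi)=u_t(\varphi)-u_0(\varphi)-\int_0^tu_s(\Lambda\varphi)\,ds-\lambda\A_{0,t}(\varphi)
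\]
is a continuous martingale with quadratic variation $2t\|\varphi\|_\gamma^2$.
\item In the filtration of $(u_{T-t})_t$, the same is true of
\[
\widehat M_t(\varphi)=u_{T-t}(\varphi)-u_T(\varphi)-\int_{T-t}^Tu_s(\Lambda\varphi)\,ds+\lambda\A_{T-t,T}(\varphi).
\]
\end{enumerate}
A measure on $C([0,\infty),\mathcal D')$ is a stationary energy solution if its restriction to each $[0,T]$ is one.
\end{definition}

\begin{rem}
By (1), $\E[\A^\varepsilon_{s,t}(\varphi)^2]\lesssim(t-s)^2/\varepsilon$. Choosing $\varepsilon\asymp(t-s)^{1/\gamma}$ in (2) gives $\E[\A_{s,t}(\varphi)^2]\lesssim(t-s)^{2-1/\gamma}$, so $\A_{0,\cdot}(\varphi)$ has a continuous version of zero quadratic variation. Up to normalization, these are the controlled solutions of \cite{GuJ} with $\theta=\gamma/2$; for those, the drift does not depend on the mollifier. As in \cite{GuJ,CG}, the word stationary refers to (1).
\end{rem}

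\subsection{The microscopic model}
Let $n\ge8$ be even, let $\T_n=\mathbb Z/n\mathbb Z$, and let $\nu_n$ be the uniform measure on
\[
\Omega_n=\Big\{\sigma\in\{-1,1\}^{\T_n}:\sum_x\sigma(x)=0\Big\}.
\]
We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ for the inner product and the norm of $L^2(\nu_n)$. The configuration $\sigma^{xy}$ is obtained by exchanging $\sigma(x)$ and $\sigma(y)$, and $\nabla_{xy}f(\sigma)=f(\sigma^{xy})-f(\sigma)$. With $r_{xy}=n^{-1}J((y-x)/n)$, the generator is $L_n=S_n+B_n$, where
\[
S_nf=\frac12\sum_{x\ne y}r_{xy}\nabla_{xy}f,\qquad
B_nf=2\lambda n^{3/2}\sum_x\one\{\sigma(x)=-1,\ \sigma(x+1)=1\}\,\nabla_{x,x+1}f.
\]
The operator $S_n$ is symmetric in $L^2(\nu_n)$. On a ring the patterns $(-1,1)$ and $(1,-1)$ occur equally often. Hence $B_n$ preserves $\nu_n$, and its adjoint is its image under the reflection $x\mapsto-x$.

The process $(\sigma_t)$ with generator $L_n$ always starts from $\nu_n$. Its density fluctuation field is $Y^n_t=Y^n(\sigma_t)$, where
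\[
Y^n(\sigma)(\varphi)=\frac1{\sqrt n}\sum_x\varphi(x/n)\sigma(x).
\]

\subsection{Main results}

\begin{thm}\label{thm:tight}
The sequence $(Y^n)_n$ is tight in $D([0,\infty),\mathcal D')$, and each of its limit points is a stationary energy solution of \eqref{sbe}.
\end{thm}

For $u$ with law $\mu$, let $\h=\h(u)$ be its mean-zero primitive. This is a standard Brownian bridge minus its spatial average. Let $\h'$ be an independent copy, let $\E'$ denote expectation over $\h'$ only, and set
\[
G(u)=\E'\Big[\min_{\T}(\h+\h')\Big],\qquad \kappa=\frac{\lambda\sqrt\pi}{2}.
\]

\begin{thm}\label{thm:weak}
Let $P$ be a limit point of $(Y^n)_n$, and let $\mathcal G_\tau$ be generated by $u_0$ and by $M_s(\varphi)$ for $s\le\tau$ and $\varphi\in C^\infty(\T)$. Then
\[
\liminf_{\tau\downarrow0}\frac1\tau\,\E_P\big[\Var\big(G(u_\tau)\,\big|\,\mathcal G_\tau\big)\big]\ge\kappa.
\]
In particular, $u$ is not adapted to its initial condition and its noise on any interval $[0,\tau]$.
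\end{thm}

The constant $\kappa$ agrees with the diffusion constant of the TASEP on a large ring, computed by Derrida, Evans and Mukamel \cite{DEM}. We do not use their result.

\begin{thm}\label{thm:nonuniq}
Let $\gamma\in(1,3/2)$ and $\lambda\ne0$.
\begin{enumerate}
\item For every $T>0$ there are stationary energy solutions $(Q_a)_{a\in(-1,1)}$ of \eqref{sbe} on $[0,T]$ such that, for $\mu$-almost every initial condition, the conditional laws $Q_a(\,\cdot\,|u_0)$ are pairwise distinct.
\item There are two distinct stationary energy solutions on $[0,\infty)$ which are invariant under all time shifts.
\end{enumerate}
\end{thm}

Together with \cite{GP20,GrP23}, this shows that for $\gamma\in(1,2]$ and $\lambda\neq0$, stationary energy solutions of \eqref{sbe} are unique in law if and only if $\gamma\ge3/2$.

\section{Tightness and characterization of the limit points}\label{sec:tight}

\subsection{Preliminaries}
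Define
\[
\En(f)=\langle f,-S_nf\rangle=\frac14\sum_{x\ne y}r_{xy}\|\nabla_{xy}f\|_2^2,\qquad
\|V\|_{-1}=\sup\{\langle V,f\rangle:\En(f)\le1\}.
\]
Since $\langle f,-L_nf\rangle\ge\En(f)$, the Kipnis--Varadhan inequality \cite[Lemma 2.4]{KLO} gives the first of the bounds
\begin{equation}\label{KV}
\E\Big[\Big(\int_0^tV(\sigma_s)ds\Big)^2\Big]\lesssim t\|V\|_{-1}^2,\qquad
\E\Big[\Big(\int_0^tV(\sigma_s)ds\Big)^2\Big]\le t^2\|V\|_2^2.
\end{equation}
The second is the Cauchy--Schwarz inequality.

We construct the process from independent Poisson clocks for $S_n$ and for $B_n$, and we use the filtration generated by these clocks and $\sigma_0$. For every $f$,
\begin{equation}\label{dynkin}
f(\sigma_t)=f(\sigma_0)+\int_0^tL_nf(\sigma_s)\,ds+M^S_t(f)+M^B_t(f),
\end{equation}
where $M^S(f)$ and $M^B(f)$ are the compensated sums of the jumps of $f$ produced by the two families of clocks. For any $f,g$, the martingales $M^S(f)$ and $M^B(g)$ have no common jumps, so they are orthogonal. Moreover,
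\begin{equation}\label{varB}
\E\big[M^B_t(f)^2\big]=-2t\langle f,B_nf\rangle.
\end{equation}

For $a:\T_n\to\R$ and $\psi\in C^\infty(\T)$, let $W_n(a)$ and $W_n^\varepsilon(\psi)$ be obtained by subtracting their $\nu_n$-means from
\[
\sum_xa(x)\sigma(x)\sigma(x+1)\qquad\text{and}\qquad\int_\T\psi(v)(Y^n*\rho_\varepsilon)(v)^2\,dv,
\]
respectively. The next result is proved in Section \ref{sec:BG}.

\begin{prop}[Second-order Boltzmann--Gibbs principle]\label{prop:BG}
For $t\le1$,
\begin{equation}\label{holder}
\E\Big[\Big(\int_0^tW_n(a)(\sigma_s)\,ds\Big)^2\Big]\lesssim\|a\|_\infty^2\,t^{2-1/\gamma}.
\end{equation}
If $\max_x|a_n(x)-\psi(x/n)|\to0$, then for each $\varepsilon$ we can write $W_n(a_n)-W_n^\varepsilon(\psi)=V_n+V_n'$ with
\begin{equation}\label{BG}
\limsup_n\|V_n\|_{-1}^2\le C_\psi\,\varepsilon^{\gamma-1},\qquad\limsup_n\|V_n'\|_2^2\le C_\psi\,\varepsilon.
\end{equation}
\end{prop}

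\subsection{Proof of Theorem \ref{thm:tight}}
Fix $\varphi\in C^\infty(\T)$, and let $\nabla_n\varphi(x)=n[\varphi(\frac{x+1}n)-\varphi(\frac xn)]$. Let $\Delta_n\varphi(x/n)=n[\nabla_n\varphi(x)-\nabla_n\varphi(x-1)]$ and
\[
\Lambda_n\varphi(x/n)=\sum_{y\ne x}r_{xy}\big[\varphi(y/n)-\varphi(x/n)\big].
\]
After symmetrizing, $\Lambda_n\varphi$ is a Riemann sum of a function which is $O(|w|^{1-\gamma})$. Hence $\Lambda_n\varphi\to\Lambda\varphi$ uniformly. The indicator in $B_n$ equals $(1-\sigma(x))(1+\sigma(x+1))/4$, and summation by parts gives
\[
S_nY^n(\varphi)=Y^n(\Lambda_n\varphi),\qquad B_nY^n(\varphi)=\lambda W_n(\nabla_n\varphi)+\lambda n^{-1/2}Y^n(\Delta_n\varphi).
\]
The generator $B_n$ has total rate $O(n^{5/2})$, and its jumps change $Y^n(\varphi)$ by $O(n^{-3/2})$. So $M^B_t(Y^n(\varphi))$ has variance $O(tn^{-1/2})$. Write $M^n(\varphi)=M^S(Y^n(\varphi))$. By \eqref{dynkin}, Doob's inequality and Lemma \ref{lem:static},
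\begin{equation}\label{decomp}
Y^n_t(\varphi)=Y^n_0(\varphi)+\int_0^tY^n_s(\Lambda\varphi)\,ds+\lambda\int_0^tW_n(\nabla_n\varphi)(\sigma_s)\,ds+M^n_t(\varphi)+o(1),
\end{equation}
where the error vanishes in $L^2$, locally uniformly in $t$.

\subsubsection*{The martingale}
The predictable quadratic variation of $M^n(\varphi)$ is the time integral of
\[
\frac1{n^2}\sum_{x\ne y}J\big(\tfrac{y-x}n\big)\big[\varphi(\tfrac yn)-\varphi(\tfrac xn)\big]^2\big(1-\sigma(x)\sigma(y)\big).
\]
This quantity is bounded uniformly in $n$ and $\sigma$. Its mean tends to $2\|\varphi\|_\gamma^2$, and by Lemma \ref{lem:static} its variance is $O(n^{-2})$. The jumps of $M^n(\varphi)$ are $O(n^{-1/2})$. Therefore $M^n_t(\varphi)$ is bounded in $L^4$. By \cite[Theorem 7.1.4]{EK}, $M^n(\varphi)$ converges to a Brownian motion of variance $2t\|\varphi\|_\gamma^2$.

\subsubsection*{Tightness}
For each $t$, $Y^n_t$ converges in law to $\mu$ by Lemma \ref{lem:static}. The two integrals in \eqref{decomp} are tight in $C([0,\infty))$ by Kolmogorov's criterion. For the first we use \eqref{KV}, and for the second we use \eqref{holder} and $2-1/\gamma>1$. Hence $Y^n(\varphi)$ is tight and its limit points are continuous. Mitoma's criterion \cite{Mit} states that a sequence of processes in the dual of a nuclear Fr\'echet space is tight if it is tight when tested against each fixed function. This gives tightness of $Y^n$, and every limit point $P$ satisfies (1) of Definition \ref{def:energy}.

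\subsubsection*{The drift}
Along a further subsequence, $\int_s^tW_n(\nabla_n\varphi)(\sigma_r)dr$ converges jointly with $Y^n$ to some $\A'_{s,t}$. The constant subtracted in $W_n^\varepsilon(\varphi')$ tends to $0$, because $\int\varphi'=0$. By \eqref{KV}, \eqref{BG} and Fatou's lemma,
\[
\E\big[(\A'_{s,t}-\A^\varepsilon_{s,t}(\varphi))^2\big]\lesssim(t-s)\varepsilon^{\gamma-1}+(t-s)^2\varepsilon.
\]
This proves (2) and shows that $\A'_{s,t}=\A_{s,t}(\varphi)$. Hence $M^n(\varphi)$ converges to $M(\varphi)$ jointly with $Y^n$. The martingale property passes to the limit by the $L^4$ bound, which proves (3).

\subsubsection*{The reversed process}
Let $\check\varphi(v)=\varphi(-v)$ and $(\mathcal R_Tu)_t(\varphi)=u_{T-t}(\check\varphi)$. The adjoint of $L_n$ is its image under reflection. Therefore
\begin{equation}\label{reversal}
\text{the restriction of $P$ to $[0,T]$ is invariant under $\mathcal R_T$,}\qquad M_t(\check\varphi)\circ\mathcal R_T=\widehat M_t(\varphi).
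\end{equation}
Thus (4) follows from (3). \qed

\section{Proof of Proposition \ref{prop:BG}}\label{sec:BG}

We follow the multi-scale scheme of \cite{GJ18,CG}. For a probability vector $q$ on $\{1,\dots,\ell\}$ with $\ell\le n/4$, extended by zero, let $W_n(a,q)$ be the centred version of
\[
\sum_x\sum_z a(x)q(z)\sigma(x)\sigma(x+z).
\]
Thus $W_n(a)=W_n(a,\delta_1)$.

\begin{lem}\label{lem:multi}
If $q\le C_0/\ell$, then, with constants depending on $C_0$,
\[
\|W_n(a)-W_n(a,q)\|_{-1}^2\lesssim\|a\|_\infty^2(\ell/n)^{\gamma-1},\qquad\|W_n(a,q)\|_2^2\lesssim\|a\|_\infty^2\,n/\ell.
\]
\end{lem}

\begin{proof}
The second bound follows from Lemma \ref{lem:static}. For the first, we begin with a single step. Let $q_1,q_2$ be probability vectors on $\{1,\dots,m\}$ with entries $O(1/m)$, where $m\le n/4$. The mean of $\sigma(x)\sigma(x+z)$ does not depend on $z\neq0$, so
\begin{gather*}
W_n(a,q_1)-W_n(a,q_2)=\sum_{y\ne y'}c_{yy'}\big(\sigma(y)-\sigma(y')\big),\\
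c_{yy'}=\sum_xa(x)q_1(y-x)q_2(y'-x)\sigma(x).
\end{gather*}
The coefficient $c_{yy'}$ involves neither $\sigma(y)$ nor $\sigma(y')$. It vanishes unless $y$ and $y'$ are within distance $m$, and $\|c_{yy'}\|_2^2\lesssim\|a\|_\infty^2m^{-3}$ by Lemma \ref{lem:static}. The change of variables $\sigma\mapsto\sigma^{yy'}$ gives
\[
\big\langle c_{yy'}(\sigma(y)-\sigma(y')),f\big\rangle=-\tfrac12\big\langle c_{yy'}(\sigma(y)-\sigma(y')),\nabla_{yy'}f\big\rangle.
\]
There are $O(nm)$ relevant pairs, and each has $r_{yy'}^{-1}\lesssim m^{1+\gamma}n^{-\gamma}$. By the Cauchy--Schwarz inequality,
\[
\|W_n(a,q_1)-W_n(a,q_2)\|_{-1}^2\lesssim\sum_{y\ne y'}\frac{\|c_{yy'}\|_2^2}{r_{yy'}}\lesssim\|a\|_\infty^2(m/n)^{\gamma-1}.
\]
Now pass from $\delta_1$ to $q$ through the uniform distributions on $\{1,\dots,2^i\}$ with $2^i\le\ell$. Since $\gamma>1$, the norms of the successive differences form a geometric sum, which is dominated by its last term.
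\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:BG}]
If $nt^{1/\gamma}\le8$, then \eqref{holder} follows from the second bound in \eqref{KV} and from $\|W_n(a)\|_2^2\lesssim n\|a\|_\infty^2$. Otherwise take $q$ uniform on $\{1,\dots,\ell\}$ with $\ell=\lceil nt^{1/\gamma}/8\rceil$. By \eqref{KV} and Lemma \ref{lem:multi}, the left side of \eqref{holder} is at most a constant times
\[
\|a\|_\infty^2\big(t(\ell/n)^{\gamma-1}+t^2n/\ell\big)\lesssim\|a\|_\infty^2t^{2-1/\gamma}.
\]

For \eqref{BG}, let $\ell=\lfloor\varepsilon n\rfloor$ and take $q(z)$ proportional to $\omega_\varepsilon(z/n)$ for $1\le z\le\ell$. Then $q(z)=(2+o(1))n^{-1}\omega_\varepsilon(z/n)\lesssim1/\ell$ as $n\to\infty$. Lemma \ref{lem:multi} gives the required bound for $V_n=W_n(a_n)-W_n(a_n,q)$.

Next consider the symmetric kernel
\[
k(w,w')=\int_\T\psi(v)\rho_\varepsilon(v-w)\rho_\varepsilon(v-w')\,dv.
\]
It vanishes if $|w-w'|\ge\varepsilon$, and $|k(w,w')-\psi(w)\omega_\varepsilon(w'-w)|\lesssim\|\psi'\|_\infty$. Since $\sigma(x)^2=1$, the function $W_n^\varepsilon(\psi)$ is the centred version of
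\[
\frac2n\sum_x\sum_{z=1}^\ell k\big(\tfrac xn,\tfrac{x+z}n\big)\sigma(x)\sigma(x+z).
\]
Hence $V_n'=W_n(a_n,q)-W_n^\varepsilon(\psi)$ is a centred quadratic form with $n\ell$ coefficients of size $O(1/n)+o(1/\ell)$. Lemma \ref{lem:static} gives $\|V_n'\|_2^2\lesssim\varepsilon+o(1)$.
\end{proof}

\section{A martingale orthogonal to the noise}\label{sec:anom}

The height function $h_\sigma:\T_n\to\R$ is defined by $h_\sigma(x)-h_\sigma(x-1)=\sigma(x)$ and $\sum_xh_\sigma(x)=0$. Let $h^n_\sigma\in C(\T)$ be the linear interpolation of $x/n\mapsto n^{-1/2}h_\sigma(x)$. Let $\sigma'$ be an independent configuration with law $\nu_n$, and use primes for probabilities and expectations over $\sigma'$ only. For an arc $I\subset\T_n$, define
\[
G_n(\sigma)=\frac1{\sqrt n}\,\E'\big[\min(h_\sigma+h_{\sigma'})\big],\qquad
\Pi_n(\sigma,I)=\mathbb P'\big(\argmin(h_\sigma+h_{\sigma'})\subset I\big).
\]
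Here $\argmin$ is the set of all minimizers. The minimum is $1$-Lipschitz in the uniform norm. So, by Lemma \ref{lem:static},
\begin{equation}\label{Gconv}
\sup_n\E[G_n^4]<\infty,\qquad (Y^n,G_n)\to(u,G(u))\ \text{ in law}.
\end{equation}

\subsection{The action of the asymmetric part}

\begin{lem}\label{lem:exact}
If $\sigma(x)=-1$, $\sigma(y)=1$ and $I$ is the arc $[x,y)=\{x,x+1,\dots,y-1\}$, then
\begin{equation}\label{gradG}
\nabla_{xy}G_n(\sigma)=\frac2{\sqrt n}\Big(\Pi_n(\sigma,I)-\frac{|I|}n\Big).
\end{equation}
Moreover, $B_nG_n=\lambda W_n(1)$.
\end{lem}

\begin{proof}
Let $\Phi(\sigma,\sigma')=\min(h_\sigma+h_{\sigma'})$. We have $h_{\sigma^{xy}}=h_\sigma+2\cdot\one_I-2|I|/n$, and any two values of $h_\sigma+h_{\sigma'}$ differ by an even integer. Therefore
\begin{equation}\label{flip}
\Phi(\sigma^{xy},\sigma')-\Phi(\sigma,\sigma')=2\cdot\one\{\argmin(h_\sigma+h_{\sigma'})\subset I\}-2|I|/n,
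\end{equation}
which gives \eqref{gradG}.

Call $x$ a valley of $\sigma$ if $(\sigma(x),\sigma(x+1))=(-1,1)$. The number of valleys is
\[
k(\sigma)=\frac14\Big(n-\sum_x\sigma(x)\sigma(x+1)\Big).
\]
Let $U$ be the event that $h_\sigma+h_{\sigma'}$ has a unique minimizer. Such a minimizer is a valley of both $\sigma$ and $\sigma'$. Apply \eqref{flip} with $I=\{x\}$ and sum over the valleys. Letting $B_n$ act on the first and then on the second variable of $\Phi$, we get
\[
B_n^{\sigma}\Phi=4\lambda n^{3/2}\big(\one_U-k(\sigma)/n\big),\qquad
B_n^{\sigma'}\Phi=4\lambda n^{3/2}\big(\one_U-k(\sigma')/n\big).
\]
Since $B_n$ preserves $\nu_n$, the second expression has zero average over $\sigma'$. Thus $\mathbb P'(U)=\E[k]/n$ for every $\sigma$. Averaging the first expression now gives $B_nG_n=4\lambda(\E[k]-k(\sigma))=\lambda W_n(1)$.
\end{proof}

\subsection{The action of the long jumps}
Fix $p\in(\gamma,3/2)$. This is the essential use of the assumption $\gamma<3/2$. By Lemma \ref{lem:overlap},
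\begin{equation}\label{overlap}
\|\Pi_n(\cdot,I)\|_2^2\lesssim(|I|/n)^p.
\end{equation}

\begin{prop}\label{prop:energy}
We have $\sup_n\En(G_n)<\infty$. For every $\delta>0$ there are functions $R_n$ on $\Omega_n$ such that
\[
\sup_n\|R_n\|_2<\infty,\qquad\limsup_n\|S_nG_n-R_n\|_{-1}^2\le\delta.
\]
\end{prop}

\begin{proof}
Consider families of functions $\beta=(\beta_{xy})_{x\ne y}$ with $\beta_{xy}=\beta_{yx}$ and $\beta_{xy}(\sigma^{xy})=-\beta_{xy}(\sigma)$. The family $\nabla G_n$ is an example. Set
\[
\dv\beta=\frac12\sum_{x\ne y}r_{xy}\beta_{xy},\qquad[\beta]^2=\frac14\sum_{x\ne y}r_{xy}\|\beta_{xy}\|_2^2.
\]
Then $\langle f,\dv\beta\rangle=-\frac14\sum_{x\neq y} r_{xy}\langle\nabla_{xy}f,\beta_{xy}\rangle$, so $\|\dv\beta\|_{-1}\le[\beta]$. By antisymmetry,
\begin{equation}\label{arcs}
[\beta]^2\le\frac1n\sum_x\sum_{z=1}^{n/2}J(z/n)\,\E\big[\beta_{x,x+z}^2\,;\,\sigma(x)=-1,\ \sigma(x+z)=1\big].
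\end{equation}
Combining this with \eqref{gradG} and \eqref{overlap}, we obtain
\[
\En(G_n)=[\nabla G_n]^2\lesssim\frac1n\sum_{z=1}^{n/2}(z/n)^{p-1-\gamma}\lesssim1.
\]

We next identify the limit of $\nabla G_n$. The function $\h+\h'$ has almost surely a unique minimizer $Z$, which is uniform on $\T$ by translation invariance. Let $\Pi(u,\cdot)$ be the conditional law of $Z$ given $u$. Let $m(u,\cdot)$ be the mean-zero function on $\T$ such that
\[
m(u,v+w)-m(u,v)=\Pi(u,[v,v+w))-w,\qquad 0<w<1.
\]
By Lemma \ref{lem:static} and Skorokhod's theorem, we can realize $\sigma$ and $\sigma'$ for all $n$ on two independent probability spaces so that $h^n_\sigma\to\h$ and $h^n_{\sigma'}\to\h'$ uniformly, almost surely. Then $Y^n(e_j)\to u(e_j)$, and the rescaled minimizers converge to $Z$. Thus, whenever $x_n/n\to v$ and $z_n/n\to w\in(0,1)$,
\begin{equation}\label{Piconv}
\Pi_n(\sigma,[x_n,x_n+z_n))\longrightarrow\Pi(u,[v,v+w))\quad\text{in }L^2.
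\end{equation}
By \eqref{overlap}, it follows that $\E[\Pi(u,[v,v+w))^2]\lesssim w^p$, and hence $\E\|m\|_\gamma^2<\infty$.

By density, we can choose $\widetilde m=\sum_{j\le K}b_j(u)e_j$ with $4\E\|m-\widetilde m\|_\gamma^2\le\delta$, where each $b_j$ is a bounded Lipschitz function of finitely many coordinates $u(e_i)$. Define
\[
\beta_{xy}=-\sum_{j\le K}\frac{b_j(Y^n(\sigma))+b_j(Y^n(\sigma^{xy}))}2\,\nabla_{xy}Y^n(e_j),\qquad R_n=\dv\beta.
\]
If $\sigma(x)=-1$ and $\sigma(y)=1$, then
\[
\beta_{xy}=\frac2{\sqrt n}\sum_{j\le K}\big(b_j(Y^n)+O(n^{-1/2})\big)\big(e_j(y/n)-e_j(x/n)\big).
\]
Apply \eqref{arcs} to $\nabla G_n-\beta$, insert this formula and \eqref{gradG}, and drop the restriction on $\sigma(x)$ and $\sigma(x+z)$. The resulting sum is an integral over $(v,w)\in\T\times(0,1/2)$, with $x=\lceil nv\rceil$ and $z=\lceil nw\rceil$. By \eqref{overlap}, the integrand is at most a constant times $w^{p-1-\gamma}$. Dominated convergence and \eqref{Piconv} yield
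\[
\limsup_n\|S_nG_n-R_n\|_{-1}^2\le\limsup_n[\nabla G_n-\beta]^2\le4\E\|m-\widetilde m\|_\gamma^2\le\delta.
\]
Finally,
\[
R_n=-\sum_{j\le K}b_j(Y^n)Y^n(\Lambda_ne_j)-\frac14\sum_{j\le K}\sum_{x\ne y}r_{xy}\big(\nabla_{xy}b_j(Y^n)\big)\big(\nabla_{xy}Y^n(e_j)\big).
\]
The first sum is bounded in $L^2$. The second is bounded uniformly, because each of its two gradients is $O(n^{-1/2}|(y-x)/n|)$.
\end{proof}

\subsection{The martingale and its limit}
Let $N^n=M^B(G_n)$. By \eqref{gradG}, its jumps are at most $2n^{-1/2}$ in absolute value.

\begin{prop}\label{prop:N}
For every $\tau>0$ we have $\E[(N^n_\tau)^2]\to\kappa\tau$. As $\tau\downarrow0$,
\[
\liminf_n\E\big[N^n_\tau\,G_n(\sigma_\tau)\big]\ge\kappa\tau-o(\tau).
\]
\end{prop}

\begin{proof}
By \eqref{varB} and Lemma \ref{lem:exact}, $\E[(N^n_\tau)^2]=-2\lambda\tau\langle G_n,W_n(1)\rangle$. Apply \eqref{BG} with $a_n\equiv1$ and $\psi\equiv1$. Since $\En(G_n)$ and $\|G_n\|_2$ are bounded,
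\[
\limsup_n\big|\langle G_n,W_n(1)-W_n^\varepsilon(1)\rangle\big|\lesssim\varepsilon^{(\gamma-1)/2}.
\]
For fixed $\varepsilon$, $W_n^\varepsilon(1)$ is bounded in $L^2$. So, by \eqref{Gconv}, $\langle G_n,W_n^\varepsilon(1)\rangle$ converges to $\Cov_\mu(G,\int(u*\rho_\varepsilon)^2)$. By Lemma \ref{lem:gauss}, this covariance tends to $-\sqrt\pi/4$ as $\varepsilon\to0$. The first assertion follows.

The variable $N^n_\tau$ is orthogonal to $G_n(\sigma_0)$ and to $M^S_\tau(G_n)$. Hence \eqref{dynkin} gives
\[
\E\big[N^n_\tau G_n(\sigma_\tau)\big]=\E\big[(N^n_\tau)^2\big]+\E\Big[N^n_\tau\int_0^\tau L_nG_n(\sigma_s)\,ds\Big].
\]
Write $L_nG_n=\lambda W_n(1)+(S_nG_n-R_n)+R_n$. By \eqref{holder}, \eqref{KV} and Proposition \ref{prop:energy},
\[
\limsup_n\E\Big[\Big(\int_0^\tau L_nG_n(\sigma_s)\,ds\Big)^2\Big]\lesssim\tau^{2-1/\gamma}+\delta\tau+C_\delta\tau^2.
\]
Since $\gamma>1$ and $\delta$ is arbitrary, the left side is $o(\tau)$. We conclude by the Cauchy--Schwarz inequality.
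\end{proof}

\begin{prop}\label{prop:H}
Let $P$ be a limit point of $(Y^n)_n$. For every $\tau\in(0,1)$ there is a bounded $\F_\tau$-measurable variable $H$ such that, for all $\varphi$ and all $0\le s\le t\le\tau$,
\begin{equation}\label{orth}
\E_P[H\,|\,u_0]=0,\qquad\E_P\big[H\,(M_t(\varphi)-M_s(\varphi))\,\big|\,\F_s\big]=0.
\end{equation}
Moreover, $\E_P[H^2]\le\kappa\tau$ and $\E_P[H\,G(u_\tau)]\ge\kappa\tau-o(\tau)$ as $\tau\downarrow0$. In particular, $H\ne0$ for all small $\tau$.
\end{prop}

\begin{proof}
Let $\zeta$ be the first time at which $|N^n|\ge1/\tau$, and put $H^n=N^n_{\tau\wedge\zeta}$. Then $|H^n|\le1/\tau+1$. Doob's inequality gives $\mathbb P(\zeta\le\tau)\lesssim\tau^3$. By H\"older's inequality and \eqref{Gconv},
\[
\big|\E[(N^n_\tau-H^n)G_n(\sigma_\tau)]\big|\le\E[(N^n_\tau)^2]^{1/2}\,\E[G_n^4]^{1/4}\,\mathbb P(\zeta\le\tau)^{1/4}\lesssim\tau^{5/4}.
\]
The stopped martingale starts from $0$ and is still orthogonal to $M^n(\varphi)$. Therefore
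\[
\E[H^nf(Y^n_0)]=0,\qquad\E\big[H^n\,\Xi(Y^n)\,(M^n_t(\varphi)-M^n_s(\varphi))\big]=0
\]
for bounded continuous $f$, and for bounded continuous functions $\Xi$ of the field at finitely many times in $[0,s]$.

Extract a further subsequence along which $(Y^n,H^n)$ converges in law to some $(u,H^\infty)$. By Section \ref{sec:tight} and \eqref{Gconv}, $M^n(\varphi)$ and $G_n(\sigma_\tau)$ converge jointly with this pair to $M(\varphi)$ and $G(u_\tau)$. They are bounded in $L^4$, so the two identities and the bounds of Proposition \ref{prop:N} pass to the limit. The variable $H=\E[H^\infty\,|\,\F_\tau]$ has all the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
By polarization and L\'evy's characterization, the processes $M(e_j)$ are independent Brownian motions in the filtration $(\F_t)$, and $M(1)=0$. In particular they are independent of $u_0$. By It\^o's representation theorem, $L^2(\mathcal G_\tau)$ is the closed span of the variables $f(u_0)$ and $\Xi\,(M_t(e_j)-M_s(e_j))$, with $s\le t\le\tau$ and $\Xi$ bounded and $\mathcal G_s$-measurable. By \eqref{orth}, $H$ is orthogonal to this space. Hence
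\[
\kappa\tau-o(\tau)\le\E_P\big[H\big(G(u_\tau)-\E_P[G(u_\tau)|\mathcal G_\tau]\big)\big]
\le\sqrt{\kappa\tau}\;\E_P\big[\Var(G(u_\tau)|\mathcal G_\tau)\big]^{1/2}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:nonuniq}}\label{sec:nonuniq}

Fix a limit point $P$ of $(Y^n)_n$.

\subsection{Irreducibility}
The next lemma ensures that the forward and backward martingales used below do not have disjoint supports. The proof adapts the logarithmic estimate of Nash \cite{Nash}.

\begin{lem}\label{lem:irred}
If $\tau>0$ and $E_0,E_1$ are Borel sets of positive $\mu$-measure, then $P(u_0\in E_0,\,u_\tau\in E_1)>0$. Equivalently, $P(u_\tau\in E_1\,|\,u_0)>0$ almost surely whenever $\mu(E_1)>0$.
\end{lem}

\begin{proof}
The operator $\sum_{x<y}\nabla_{xy}$ on $\Omega_n$ has spectral gap $n$ \cite{DS}. Since $r_{xy}\gtrsim1/n$, there is $c>0$ such that $\En(f)\ge c\Var(f)$ for all $n$ and $f$.

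Let $f:\Omega_n\to(0,1]$ have mean at least $c_0\in(0,1)$. Put $f_s=e^{sL_n}f$ and $\Psi(s)=-\E[\log f_s]$. Since $t-1\ge\log t$, we have $\E[B_nf_s/f_s]\ge\E[B_n\log f_s]=0$. Since $t+t^{-1}-2\ge(\log t)^2$, the symmetry of $S_n$ gives $\E[S_nf_s/f_s]\ge\En(\log f_s)$. Also $\nu_n(f_s\ge c_0/2)\ge c_0/2$, because $f_s\le1$ and $\E[f_s]\ge c_0$. Therefore
\[
\Psi'(s)\le-c\Var(\log f_s)\le-\frac{cc_0}2\Big(\Psi(s)-\log\frac2{c_0}\Big)_+^2.
\]
It follows that $\Psi(\tau)\le K:=\log(2/c_0)+2/(cc_0\tau)$, whatever the value of $\Psi(0)$. By Markov's inequality, $f_\tau\ge e^{-2K/c_0}$ outside a set of measure at most $c_0/2$. Thus, if $g:\Omega_n\to[0,1]$ has mean at least $c_0$,
\[
\E[g(\sigma_0)f(\sigma_\tau)]\ge\frac{c_0}2e^{-2K/c_0}.
\]
By continuity, this also holds if $f$ is allowed to vanish.

Take $c_0<\min(\mu(E_0),\mu(E_1))$. Apply the bound to $[0,1]$-valued continuous functions of finitely many coordinates of $Y^n$ whose $\mu$-means exceed $c_0$, and let $n\to\infty$. Then approximate $\one_{E_0}$ and $\one_{E_1}$ in $L^1(\mu)$ by such functions.
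\end{proof}

\subsection{Concatenation}
Let $Q$ be a stationary energy solution on $[0,\tau]$. Define $Q^\otimes$ on $C([0,\infty),\mathcal D')$ as follows. The first block $[0,\tau]$ has law $Q$. Given the path up to time $k\tau$, the next block is sampled from the conditional law of $Q$ given the initial value $u_{k\tau}$.

All blocks then have law $Q$, and the past and the future are conditionally independent given $u_{k\tau}$. Conditions (1) and (2) of Definition \ref{def:energy} hold for $Q^\otimes$; for (2), split $[s,t]$ at the multiples of $\tau$.

Write $M_{s,t}$ and $\widehat M_{s,t}$ for the increments of the forward and backward processes over the time interval $[s,t]$, for a fixed test function. Let $\F^t=\sigma(u_r:r\ge t)$. If $[s,t]$ lies in one block, conditional independence gives
\[
\E[M_{s,t}\,|\,\F_s]=0,\qquad\E[\widehat M_{s,t}\,|\,\F^t]=0.
\]
By additivity this holds for all $s\le t$, and the quadratic variations add up as well. Hence $Q^\otimes$ is a stationary energy solution.

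\subsection{Proof of item (1)}
Choose $\tau\le T/4$ so small that the variable $H$ of Proposition \ref{prop:H} is non-zero, and normalize it so that $|H|\le1$. Let $P^\otimes$ be the concatenation of the restriction of $P$ to $[0,\tau]$. In this subsection, $\E$ denotes expectation under $P^\otimes$.

Let $H^+$ be $H$ evaluated on the block $[3\tau,4\tau]$, and let $H^-$ be $H\circ\mathcal R_\tau$ evaluated on the block $[\tau,2\tau]$. By \eqref{orth}, \eqref{reversal} and conditional independence,
\begin{align}
\E[H^+\,|\,\F_{3\tau}]&=0,&\E[H^+M_{s,t}\,|\,\F_s]&=0\quad\text{if }[s,t]\subset[3\tau,4\tau],\label{plus}\\
\E[H^-\,|\,\F^{2\tau}]&=0,&\E[H^-\widehat M_{s,t}\,|\,\F^t]&=0\quad\text{if }[s,t]\subset[\tau,2\tau].\label{minus}
\end{align}
For $a\in(-1,1)$ define
\[
dQ_a=(1+aH^-H^+)\,dP^\otimes.
\]
By \eqref{plus}, $Q_a$ coincides with $P^\otimes$ on $\F_{3\tau}$. By \eqref{minus}, it coincides with $P^\otimes$ on $\F^{2\tau}$. So $Q_a$ is a probability measure under which every $u_t$ has law $\mu$. Its density is bounded above and away from zero. Hence the energy estimate, the process $\A$ and the quadratic variations are inherited from $P^\otimes$.

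For the forward martingale property, we must show that $\E[H^-H^+\,\Xi\,M_{s,t}]=0$ for every bounded $\F_s$-measurable $\Xi$. We may assume that $[s,t]$ lies in one block.
\begin{itemize}
\item If $t\le3\tau$, then $H^-\Xi M_{s,t}$ is $\F_{3\tau}$-measurable, and we use the first identity in \eqref{plus}.
\item If $[s,t]\subset[3\tau,4\tau]$, then $H^-\Xi$ is $\F_s$-measurable, and we use the second identity in \eqref{plus}.
\item If $s\ge4\tau$, then $H^-H^+\Xi$ is $\F_s$-measurable, and we use the martingale property under $P^\otimes$.
\end{itemize}
The backward property follows in the same way from \eqref{minus}, with $\Xi$ now $\F^t$-measurable. The three cases are $s\ge2\tau$, $[s,t]\subset[\tau,2\tau]$ and $t\le\tau$. Thus $Q_a$ is a stationary energy solution.

It remains to show that these solutions are different. The function $\E[(H^+)^2\,|\,u_{3\tau}]$ is positive on a set of positive $\mu$-measure. By Lemma \ref{lem:irred} applied on $[2\tau,3\tau]$, we get $\E[(H^+)^2\,|\,\F_{2\tau}]>0$ almost surely. Since $H^-\ne0$, this gives
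\begin{equation}\label{nonzero}
\E[(H^-H^+)^2]>0.
\end{equation}
So $\E[(H^-H^+)^2\,|\,u_\tau]$ is positive on a set of positive $\mu$-measure. By Lemma \ref{lem:irred} applied on $[0,\tau]$, we get $\E[(H^-H^+)^2\,|\,u_0]>0$ almost surely. Finally, $\E[H^-H^+\,|\,u_0]=0$, so
\[
\E_{Q_a}[H^-H^+\,|\,u_0]=a\,\E[(H^-H^+)^2\,|\,u_0].
\]
For almost every $u_0$ the right side is an injective function of $a$. Since $H^-H^+$ is $\F_T$-measurable, item (1) follows.

\subsection{Proof of item (2)}
Let $\theta_s$ denote the time shift by $s$, acting on paths and on their laws. Let $Q_a^\otimes$ be the concatenation of the restriction of $Q_a$ to $[0,4\tau]$, so that $Q_0^\otimes=P^\otimes$. The measure $Q_a^\otimes$ is invariant under $\theta_{4\tau}$. Therefore
\[
\overline Q_a=\frac1{4\tau}\int_0^{4\tau}\theta_sQ_a^\otimes\,ds
\]
is invariant under all shifts. Each $\theta_sQ_a^\otimes$ is a stationary energy solution, with a constant in the energy estimate that is uniform in $s\in[0,4\tau]$. Under all these measures, $\A$ is the almost sure limit of $\A^\varepsilon$ along $\varepsilon=2^{-k}$. The remaining conditions are preserved by mixtures, so $\overline Q_a$ is a stationary energy solution.

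Suppose that $\overline Q_a=\overline Q_0$ for some $a\ne0$. By Lemma \ref{lem:irred}, the stationary Markov chain $(u_{4k\tau})_k$ under $P^\otimes$ has no non-trivial invariant set. The same is then true for the chain of blocks of length $4\tau$, so $P^\otimes$ is ergodic under $\theta_{4\tau}$. It is also invariant under $\theta_\tau$. Both properties pass to each $\theta_sP^\otimes$. Hence, for every bounded measurable $F$,
\[
\frac1k\sum_{i<k}(F-F\circ\theta_\tau)\circ\theta_{4i\tau}\longrightarrow0\qquad\overline Q_0\text{-almost surely}.
\]
By our assumption, this also holds $\theta_sQ_a^\otimes$-almost surely for almost every $s$. Taking expectations, $F-F\circ\theta_\tau$ has mean zero under $\theta_sQ_a^\otimes$ for almost every $s$. Letting $F$ range over a countable determining class, we find an $s$ such that $\theta_sQ_a^\otimes$ is invariant under $\theta_\tau$. Applying $\theta_{4\tau-s}$, we see that $Q_a^\otimes$ is invariant under $\theta_\tau$.

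However, under $Q_a^\otimes$ the path on $[0,3\tau]$ has the same law as under $P^\otimes$, while by \eqref{nonzero} the path on $[\tau,4\tau]$ does not. This is a contradiction, so $\overline Q_a\ne\overline Q_0$. \qed

\appendix
\section{Estimates on the invariant measure}\label{app}

\begin{lem}\label{lem:static}
The following hold under $\nu_n$.
\begin{enumerate}
\item $\E[(\sum_xb(x)\sigma(x))^2]\le2\sum_xb(x)^2$ and $\Var(\sum_{x\ne y}f(x,y)\sigma(x)\sigma(y))\lesssim\sum_{x\ne y}f(x,y)^2$.
\item The law of any $k\le n/2$ coordinates has a density with respect to the uniform measure on $\{-1,1\}^k$ which is bounded by a universal constant.
\item $\sup_n\E\|h^n_\sigma\|_\infty^4<\infty$, and $(Y^n,h^n_\sigma)$ converges in law in $\mathcal D'\times C(\T)$ to $(u,\h(u))$, where $u$ has law $\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\sum_x\sigma(x)=0$, a product of two distinct coordinates has mean $-1/(n-1)$, and a product of four has mean $3/((n-1)(n-3))$. Thus $\Cov(\sigma(x)\sigma(y),\sigma(x')\sigma(y'))$ is $O(1)$, $O(n^{-1})$ or $O(n^{-2})$ according as the two pairs share two sites, one site or none. Both covariance matrices in (1) therefore have bounded absolute row sums, which proves (1).

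Any prescribed values of $k\le n/2$ coordinates have probability at most $\max_j\binom{n-k}j/\binom n{n/2}\lesssim2^{-k}$, which proves (2).

The moment bound in (3) follows from (2) and Doob's inequality, applied on each half of the ring. The convergence of $h^n_\sigma$ is the invariance principle for sampling without replacement \cite[Theorem 24.1]{Bil}. The convergence of $Y^n$ follows by summation by parts.
\end{proof}

\begin{lem}\label{lem:wedge}
Let $(\xi_i,\xi_i',\xi_i'')_{i\ge1}$ be independent and uniform on $\{-1,1\}^3$, and let $X_j=\sum_{i\le j}(\xi_i+\xi_i',\,\xi_i+\xi_i'')$. For every $p\in(1,3/2)$ there is $C$ such that, for $D\ge0$ and $N\ge1$,
\[
\mathbb P\big(X_j\in[-D,\infty)^2\text{ for all }j\le N\big)\le C(1+D)^pN^{-p/2}.
\]
\end{lem}

\begin{proof}
Define $A:\R^2\to\mathbb C$ by $A(x_1,x_2)=(x_1+x_2)/\sqrt6+i(x_1-x_2)/\sqrt2$. The steps of $AX$ are bounded, centred and have identity covariance. The map $A$ sends $[0,\infty)^2$ onto the wedge $\mathcal K=\{|\arg z|\le\pi/3\}$.

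Fix $p'\in(p,3/2)$ and let $U(z)=|z|^p\cos(p'\arg z)$. On $\mathcal K$ we have $U(z)\asymp|z|^p$ and
\[
\Delta U(z)=(p^2-p'^2)|z|^{-2}U(z),
\]
while the third derivatives of $U$ are $O(|z|^{p-3})$. By Taylor's formula there are $c>0$ and a large $d>0$ such that, for all $z\in d+\mathcal K$,
\[
z+AX_1\in\mathcal K,\qquad\E[U(z+AX_1)]\le U(z)-c|z|^{p-2}.
\]
Let $Z_j=d+A(X_j+(D,D))$, and let $\zeta$ be its exit time from $d+\mathcal K$. The event in the statement is $\{\zeta>N\}$. The process
\[
U(Z_{j\wedge\zeta})+c\sum_{i<j\wedge\zeta}|Z_i|^{p-2}
\]
is a non-negative supermartingale with initial value $O((1+D)^p)$. On $\{\zeta>N\}$, either $|Z_j|\ge\sqrt N$ for some $j\le N$, or $\sum_{i<N}|Z_i|^{p-2}\ge N^{p/2}$. In both cases the supermartingale reaches a constant multiple of $N^{p/2}$. The maximal inequality ends the proof.
\end{proof}

\begin{lem}\label{lem:overlap}
For every $p\in(1,3/2)$ and every arc $I\subset\T_n$, we have $\|\Pi_n(\cdot,I)\|_2^2\lesssim(|I|/n)^p$.
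\end{lem}

\begin{proof}
We may assume that $I=\{a,\dots,b\}$ has at most $n/4$ sites. Let $\sigma,\sigma',\sigma''$ be independent with law $\nu_n$, and put $g_1=h_\sigma+h_{\sigma'}$ and $g_2=h_\sigma+h_{\sigma''}$. Then
\[
\|\Pi_n(\cdot,I)\|_2^2=\mathbb P(\argmin g_1\subset I,\ \argmin g_2\subset I).
\]
Let $D$ be the larger of the oscillations of $g_1$ and $g_2$ on $I$, and let $N=\lfloor n/8\rfloor$. On the event above,
\[
g_i(b+j)-g_i(b)\ge-D,\qquad g_i(a-j)-g_i(a)\ge-D,\qquad i=1,2,\quad j\le N.
\]
These inequalities involve at most $n/2$ coordinates of each configuration. By Lemma \ref{lem:static}(2), we may take these coordinates independent at the cost of a constant factor. Then $D$ and the two planar walks, to the right of $b$ and to the left of $a$, are independent. Each walk has the law of $X$ in Lemma \ref{lem:wedge}. Hence the probability is at most a constant times $N^{-p}\,\E[(1+D)^{2p}]$, and $\E[(1+D)^{2p}]\lesssim|I|^p$ by Doob's inequality.
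\end{proof}

\begin{lem}\label{lem:gauss}
As $\varepsilon\to0$, $\Cov_\mu\big(G,\int_\T(u*\rho_\varepsilon)^2\big)\to-\sqrt\pi/4$.
\end{lem}

\begin{proof}
Let $g_j$ be the mean-zero primitive of $e_j$, so that $\h=\sum_ju(e_j)g_j$. Both $e_j$ and $g_j$ are eigenfunctions of convolution with $\omega_\varepsilon$, with the same eigenvalue $c_j$. The $c_j$ decay rapidly, and $\int(u*\rho_\varepsilon)^2=\sum_jc_ju(e_j)^2$.

The variable $\min(\h+\h')$ is Lipschitz in $u(e_j)$. Its derivative is almost surely $g_j(Z)$, where $Z$ is the unique minimizer. Gaussian integration by parts gives
\[
\Cov_\mu\Big(G,\int_\T(u*\rho_\varepsilon)^2\Big)=\sum_jc_j\,\E[u(e_j)g_j(Z)]=\E[(\omega_\varepsilon*\h)(Z)]\longrightarrow\E[\h(Z)].
\]
By the symmetry between $\h$ and $\h'$,
\[
\E[\h(Z)]=\tfrac12\E[\min(\h+\h')]=2^{-1/2}\,\E[\min\h].
\]
The minimum of a standard Brownian bridge has mean $-\sqrt{\pi/8}$, and its spatial average has mean zero. So the limit equals $-\sqrt\pi/4$.
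\end{proof}

\begin{thebibliography}{99}
\bibitem{Bil} P. Billingsley, \emph{Convergence of Probability Measures}, Wiley, 1968.
\bibitem{CG} P. Cardoso and P. Gon\c calves, Regional fractional stochastic Burgers from random interactions, arXiv preprint, December 2024.
\bibitem{DEM} B. Derrida, M. R. Evans and D. Mukamel, Exact diffusion constant for one-dimensional asymmetric exclusion models, \emph{J. Phys. A} 26 (1993).
\bibitem{DS} P. Diaconis and M. Shahshahani, Time to reach stationarity in the Bernoulli--Laplace diffusion model, \emph{SIAM J. Math. Anal.} 18 (1987).
\bibitem{DGK} A. Dunlap, Y. Gu and T. Komorowski, Fluctuation exponents of the KPZ equation on a large torus, arXiv:2111.03650.
\bibitem{EK} S. N. Ethier and T. G. Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.
\bibitem{GJ14} P. Gon\c calves and M. Jara, Nonlinear fluctuations of weakly asymmetric interacting particle systems, \emph{Arch. Ration. Mech. Anal.} 212 (2014).
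\bibitem{GJ18} P. Gon\c calves and M. Jara, Density fluctuations for exclusion processes with long jumps, \emph{Probab. Theory Related Fields} 170 (2018).
\bibitem{GrP23} L. Gr\"afner and N. Perkowski, Energy solutions and generators of singular SPDEs, lecture notes, 2023.
\bibitem{GrP24} L. Gr\"afner and N. Perkowski, Weak well-posedness of energy solutions to singular SDEs with supercritical distributional drift, arXiv:2407.09046.
\bibitem{GPP} L. Gr\"afner, N. Perkowski and S. Popat, Energy solutions of singular SPDEs on Hilbert spaces with applications to domains with boundary conditions, arXiv:2411.07680.
\bibitem{GK} Y. Gu and T. Komorowski, Effective diffusivities in periodic KPZ, arXiv:2306.11219.
\bibitem{GuJ} M. Gubinelli and M. Jara, Regularization by noise and stochastic Burgers equations, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 1 (2013), 325--350.
\bibitem{GP18} M. Gubinelli and N. Perkowski, Energy solutions of KPZ are unique, \emph{J. Amer. Math. Soc.} 31 (2018).
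\bibitem{GP20} M. Gubinelli and N. Perkowski, The infinitesimal generator of the stochastic Burgers equation, \emph{Probab. Theory Related Fields} 178 (2020).
\bibitem{HZZ} M. Hofmanov\'a, R. Zhu and X. Zhu, A class of supercritical/critical singular stochastic PDEs: existence, non-uniqueness, non-Gaussianity, non-unique ergodicity, arXiv:2205.13378.
\bibitem{JY} J. Jacod and M. Yor, \'Etude des solutions extr\'emales et repr\'esentation int\'egrale des solutions pour certains probl\`emes de martingales, \emph{Z. Wahrsch. Verw. Gebiete} 38 (1977).
\bibitem{KLO} T. Komorowski, C. Landim and S. Olla, \emph{Fluctuations in Markov Processes}, Springer, 2012.
\bibitem{Mit} I. Mitoma, Tightness of probabilities on $C([0,1];\mathcal S')$ and $D([0,1];\mathcal S')$, \emph{Ann. Probab.} 11 (1983).
\bibitem{Nash} J. Nash, Continuity of solutions of parabolic and elliptic equations, \emph{Amer. J. Math.} 80 (1958).
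\end{thebibliography}

\end{document}
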